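\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}

\newtheorem*{bthm}{Main Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\hg}{\hat g}

\title[Einstein metrics in arbitrary rank]{Einstein metrics with prescribed\\ Furstenberg boundary in arbitrary rank}
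\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a symmetric space of noncompact type, of any rank, with no
hyperbolic plane factor. We prove that every small globally integrable
deformation of the geometric structure on its Furstenberg boundary is the
conformal infinity of a complete Einstein metric, which is locally unique. The
rank one factors may be replaced by stable asymptotically hyperbolic Einstein
spaces. Biquard and Mazzeo had treated products of two rank one spaces. We
obtain infinite dimensional families of Einstein deformations of four
irreducible spaces of rank two, and show that the theorem fails if a
hyperbolic plane factor is allowed.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric space of noncompact type is an Einstein manifold, and one expects
the Einstein metrics near it to be governed by geometric structures at
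infinity. In rank one the models are the hyperbolic spaces $\KK H^m$, with
$\KK=\RR,\CC,\HH$ or $\OO$. Graham and Lee \cite{GL} filled in every conformal
structure near the round one by an Einstein metric, and Biquard \cite{Biq} did
the same for CR and quaternionic contact structures. The resulting metrics are
called asymptotically $\KK$ hyperbolic, or A$\KK$H. Later work allows more
general backgrounds \cite{Lee,BR}, rougher data \cite{BL}, and distributions
whose nilpotent model varies from point to point \cite{AB}.

Biquard and Mazzeo \cite{BM06,BM11} proposed to extend this correspondence to
all ranks, with the Furstenberg boundary in place of the sphere at infinity.
In \cite{BM11} they did so for products of two rank one spaces. We know of no
such existence theorem for three or more factors, or for an irreducible space
of higher rank. In the opposite direction, Bamler \cite{Bam} proved that if
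there is no real or complex hyperbolic factor, then an Einstein metric which is
$(1+\e)$-bi-Lipschitz to the symmetric one is isometric to it. Deformations of
these spaces can therefore be close to the symmetric metric only locally.

In this paper we solve the existence problem in all ranks. Einstein metrics
are normalized throughout by
\[
\cE(g):=\Ric^g+g=0 .
\]
After gauge fixing, the linearization of this equation is $\frac12L^g$, where
$L^g=\nabla^*\nabla-2\mathring R$. We call an A$\KK$H Einstein space
\emph{stable} if $L^g$ has no $L^2$ eigenvalue in $(-\infty,0]$. In dimension
at least three, negative sectional curvature implies stability by Koiso's
Bochner formula \cite[\S12.H]{Bes}. This covers the hyperbolic spaces and their
convex cocompact quotients.

The boundary structures in the following statement are defined in
\S\ref{sec:bdry}, together with a function $\rho$ which tends to zero exactly
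at the Furstenberg boundary. The approximate solution $\hg_\fc$ is constructed
in \S\ref{sec:approx}.

\begin{bthm}
Let $(M,g^0)$ be a product of finitely many manifolds of dimension at least
three, each of which is an irreducible symmetric space of noncompact type or a
stable A$\KK$H Einstein space. Let $\fc^0$ be the induced structure on its
Furstenberg boundary, and fix $0<\kappa<1$. For every small $\nu>0$ there are
$\e_0,\delta,C>0$ with the following property.

Every globally integrable $G$-conformal structure $\fc$ which is $\e$-close to
$\fc^0$, with $\e\le\e_0$, is the conformal infinity of a complete Einstein
metric $g$ on $M$ such that
\[
\|g-\hg_\fc\|_{\rho^\nu\Lambda^{2,\kappa}}\le C\e .
\]
Any Einstein metric within distance $\delta$ of $g$ in this norm is isometric
to $g$.
\end{bthm}

The conformal metrics in $\fc$ need only be H\"older continuous and close in
$C^{0,\kappa}$, whereas \cite{BM11} uses smooth metrics close in
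$C^{2,\kappa}$. Those belonging to a real or complex hyperbolic factor may
depend on all the boundary variables. For many irreducible spaces the boundary
structure is rigid \cite{Yam}, but not for all. By perturbing the four
classical projective planes we obtain infinite dimensional families of
Einstein metrics, locally close to the symmetric one, on
\begin{equation}\label{eq:four}
\mathrm{SL}_3(\RR)/\mathrm{SO}_3,\quad \mathrm{SL}_3(\CC)/\mathrm{SU}_3,\quad
\mathrm{SL}_3(\HH)/\mathrm{Sp}_3,\quad \mathrm E_6^{-26}/\mathrm F_4
\end{equation}
(Theorem \ref{th:planes}). Neither of the two restrictions in the symmetric
case can be dropped. The statement is false for $\RR H^2\times\RR H^{n+1}$,
$n\ge2$ (Theorem \ref{th:H2}), and the existence of a nearly symmetric filling
forces the boundary foliations to have compact leaves (Proposition
\ref{pr:nec}).

There are two respects in which we do not recover \cite{BM11}. The theorem
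there allows $L^g$ to have negative eigenvalues on the two factors, and it
describes the metric along the codimension one faces at infinity. Also, we do
not prove that every nearby Einstein metric comes from a boundary structure.

The method of \cite{BM11} is to solve a coupled system on each face, so that
the remaining error decays in every direction, and then to build a parametrix.
We avoid both steps by showing that $L^g$ is already invertible on tensors
which decay \emph{only at the Furstenberg boundary}. The reason is that
Brownian motion drifts into the interior of the Weyl chamber, while by
Bamler's estimates the semigroup $e^{-tL}$ grows at most subexponentially on
bounded tensors. The resulting decay can be tested at one fixed time, so it
persists for metrics which are only locally close to $g^0$. Along the walls of
the chamber the error then need only be small. Global integrability is what
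allows us to arrange this.

We write $\Lambda^{m,\kappa}$ for the H\"older spaces of a complete metric,
defined by covariant derivatives and parallel transport along geodesics of
length at most one. For a positive function $w$ with Lipschitz logarithm, the
norm of $w\Lambda^{m,\kappa}$ is the supremum over $z$ of $w(z)^{-1}$ times
the norm on the unit ball at $z$. Schauder estimates are applied after lifting
by the exponential map, so their constants depend only on H\"older bounds for
the curvature.

Sections \ref{sec:bdry} and \ref{sec:approx} contain the geometric
constructions and \S\ref{sec:lin} the linear theory. The Main Theorem is proved
in \S\ref{sec:solve}. Projective planes are treated in \S\ref{sec:planes}, and
the necessity of the hypotheses in \S\ref{sec:sharp}.

\section{Structures on the Furstenberg boundary}\label{sec:bdry}

\subsection*{Polar coordinates}
Let first $M=G/K$ be an irreducible symmetric space with base point $o$ and
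Cartan decomposition $\fk\oplus\fp$. Fix a maximal abelian $\fa\subset\fp$ and
an open Weyl chamber $\fa^+$. Let $\Sigma$ be the set of positive roots and
$\alpha_1,\dots,\alpha_r$ the simple ones. Each point is $z=ke^{H(z)}o$ for a
unique $H(z)\in\overline{\fa^+}$, and $H$ is $1$-Lipschitz. The set
$\{H\in\fa^+\}$ is $X\times\fa^+$, where $X=K/Z_K(\fa)$ is the Furstenberg
boundary. The root decomposition gives $TX=\bigoplus_{\alpha\in\Sigma}E^0_\alpha$
and metrics $\gamma^0_\alpha$ on the summands, with
\[
g^0=|dH|^2+\sum_{\alpha\in\Sigma}4\sinh^2\alpha(H)\,\gamma^0_\alpha .
\]
For $I\subset\{1,\dots,r\}$ let $\fa_I=\bigcap_{i\in I}\ker\alpha_i$, and let
$K_I$ be its centralizer in $K$. The projection $\pi^0_I:X\to X_I=K/K_I$ has
connected fibres.

If $M$ is A$\KK$H, we take $\fa$ and $\Sigma\subset\{\alpha_1,2\alpha_1\}$ from
$\KK H^m$, and $X=\partial M$. We write a collar as $X\times\fa^+$ and extend
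the coordinate $H$ by zero. The conformal infinity gives a distribution
$E^0_{\alpha_1}$, a complement $E^0_{2\alpha_1}$ and metrics
$\gamma_\alpha^0$; see \cite[\S2]{BM11}. We put $X_\emptyset=X$ and let
$X_{\{1\}}$ be a point.

For a product $M=\prod M_j$ we take the products of the boundaries $X_j$ and of
the fibrations, and the direct sum of the root systems. Set
\[
x_i=e^{-\alpha_i(H)},\qquad \rho=x_1+\dots+x_r .
\]
For linear forms on $\fa_I$, and in particular on $\fa=\fa_\emptyset$, we write
$\beta\le\beta'$ if $\beta'-\beta$ is a nonnegative combination of the
restrictions of the $\alpha_i$, $i\notin I$.

\subsection*{$G$-conformal structures}
The next two definitions are adapted from \cite{BM06,BM11}. As in \cite{AB}, we
allow the nilpotent model to vary.

\begin{defi}
A smooth splitting $TX=\bigoplus_{\alpha\in\Sigma}E_\alpha$ is
\emph{admissible} if
\begin{equation}\label{eq:br}
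[E_\alpha,E_{\alpha'}]\subset\bigoplus_{\alpha''\le\alpha+\alpha'}E_{\alpha''}.
\end{equation}
The $E_{\alpha+\alpha'}$ components of these brackets then make each $T_yX$ a
graded nilpotent Lie algebra; let $N_y$ be its simply connected group. A
\emph{$G$-conformal structure} $\fc$ is an admissible splitting with metrics
$\gamma_\alpha$ of class $C^{0,\kappa}$ on the $E_\alpha$, such that for every
$y$ the homogeneous metric $|dH|^2+\sum e^{2\alpha(H)}\gamma_\alpha(y)$ on
$N_y\times\fa$ is Einstein. A metric $g$ on $M$ has \emph{conformal infinity}
$\fc$ if $|g-g_\fc|_{g_\fc}=O(\rho^\nu)$ as $\rho\to0$ for some $\nu>0$, where
\[
g_\fc=|dH|^2+\sum e^{2\alpha(H)}\gamma_\alpha\qquad\text{on }X\times\fa^+ .
\]
\end{defi}

The Einstein condition holds whenever the graded metric Lie algebras are
isomorphic to the standard one. Thus $\fc^0=(E^0_\alpha,\gamma^0_\alpha)$ and
all the $(G_1\times G_2)$-conformal structures of \cite{BM11} are examples. A
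smooth conformal change $\gamma_\alpha\mapsto e^{2\alpha(f)}\gamma_\alpha$,
with $f:X\to\fa$, amounts to the substitution $H\mapsto H+f$ up to $O(\rho)$.
We always work with a fixed representative.

Let $(\theta^a)$ be a local coframe on $X$ with $\theta^a\in E_{\beta_a}^*$.
Condition \eqref{eq:br} says that
\begin{equation}\label{eq:dtheta}
d\theta^a=\sum_{\beta_b+\beta_c\ge\beta_a}c^a_{bc}\,\theta^b\wedge\theta^c .
\end{equation}
The associated coframe on $X\times\fa^+$ is
\begin{equation}\label{eq:cof}
\big(dH,\ e^{\beta_a(H)}\theta^a\big).
\end{equation}
In this coframe for $\fc^0$, the coefficients of $g^0-g_{\fc^0}$ and all their
derivatives on $X\times\fa$ are $O(\rho^{\nu_0})$ as $\rho\to0$, for some
$\nu_0\in(0,1]$. For A$\KK$H factors we include this in the definition. It
follows from the polyhomogeneity which is the standing convention of
\cite{BM11}.

For a nonzero restriction $\beta$ of a root to $\fa_I$, put
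\[
\cF_I=\bigoplus_{\alpha|_{\fa_I}=0}E_\alpha,\qquad
C_I^\beta=\bigoplus_{\alpha|_{\fa_I}\ge\beta}E^*_\alpha .
\]
By \eqref{eq:br}, $\cF_I$ is integrable. Moreover $C_I^\beta$ annihilates
$\cF_I$ and is invariant under the flows of its sections.

\begin{defi}\label{de:gi}
An admissible splitting is \emph{globally integrable} if, for every $I$, there
is a smooth fibration $\pi_I:X\to X_I$ with $\ker d\pi_I=\cF_I$ such that the
$C_I^\beta$ are pulled back from $X_I$. We take $\pi_\emptyset=\mathrm{id}$.
The splitting is \emph{$\e$-close} to the standard one if the projections onto
the $E_\alpha$ and the maps $\pi_I$ are within $\e$ of the standard ones, in
$C^{2,\kappa}$ and $C^{3,\kappa}$ respectively. For a $G$-conformal structure
we require in addition that
$\|\gamma_\alpha-\gamma^0_\alpha\|_{C^{0,\kappa}}\le\e$.
\end{defi}

The condition on $C_I^\beta$ is automatic when the fibres are connected. We use
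the same symbol for the resulting subbundle of $T^*X_I$. In the setting of
\cite{BM11} one has $\pi_I=\pi_I^0$. The following reduction extends an
observation made there.

\begin{lemm}\label{le:prod}
It suffices to prove the Main Theorem when the splitting of $\fc$ is a product
of globally integrable splittings of the $TX_j$.
\end{lemm}

\begin{proof}
Let $I_j$ consist of the indices not belonging to the $j$th factor, so that
$X_{I_j}=X_j$. Then $\psi=(\pi_{I_j})_j$ is a diffeomorphism of $X$, within
$O(\e)$ of the identity in $C^{3,\kappa}$. By cutting off an isotopy,
$\psi\times\mathrm{id}$ extends from $\{\min\alpha_i(H)\ge2\}$ to a
diffeomorphism of $M$. So we may replace $\fc$ by $\psi_*\fc$, which is
$O(\e)$-close to $\fc^0$, and assume that $\pi_{I_j}$ is the projection.

Now the $E_\alpha$ belonging to the $j$th factor are tangent to the slices
parallel to $X_j$. On any one slice they form a globally integrable splitting.
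Take the product of these splittings. It has the same bundles
$C_\emptyset^\alpha$ as the original one, since each of these is pulled back
from a factor. Hence the two coframes are related by
$\tilde\theta^a=\theta^a+\sum_{\beta_b>\beta_a}f^a_b\theta^b$, with
$f^a_b=O(\e)$ in $C^{2,\kappa}$. Give $\gamma_\alpha$ the same coefficients in
the new coframe. This leaves the metric Lie algebras unchanged and alters
$g_\fc$ by $O(\rho)$.
\end{proof}

\section{Approximate Einstein metrics}\label{sec:approx}

Until the last subsection, $M$ is a single factor, and we are given only a
globally integrable splitting, $\e$-close to the standard one. We construct a
complete metric $\hg$ which is everywhere locally close to $g^0$. To do so we
keep the coefficients of $g^0$ and deform the coframes in which they are
written. In the language of \cite{ALN}, we deform a Lie structure at infinity.

\subsection*{Coordinates near the walls}
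For $0<s\le1$ let
\[
U_I^s=\{\alpha_i(H)<3|I|+s\ \text{ for } i\in I,\quad
\alpha_i(H)>3|I|+3-s\ \text{ for } i\notin I\}\subset M .
\]
These sets cover $M$ for every $s$. Indeed, order the $\alpha_i(H)$
increasingly, let $m\ge0$ be maximal such that the $m$th is at most $3m$, and
let $I$ index the first $m$. Also, $U^s_I$ and $U^s_J$ meet only if $I\subset J$
or $J\subset I$. For if $|I|\le|J|$ and $i\in I\setminus J$, a common point
would have $3|J|+2<\alpha_i(H)<3|I|+1$.

In the symmetric case, let $\fp^I$ be the orthogonal complement of $\fa_I$ in
its centralizer in $\fp$, and let $N_I=K\times_{K_I}\fp^I$. The map
$([k,Z],A)\mapsto ke^{Z+A}o$ identifies $U^s_I$ with an open subset of
$N_I\times\fa_I$. On this set $Z$ is bounded and $A=A_I$ is the orthogonal
projection of $H$. In particular $e^{-\beta(A)}$ is bounded for each
$\beta\ge0$. Let $p_I^0:U^s_I\to X_I$ be the projection.

Choose a local section $k$ of $K\to X_I$, and let $\vartheta_\beta$ be the
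component of $k^{-1}dk$ corresponding to the roots which restrict to
$\beta\neq0$. The $\fp$ part of the Maurer--Cartan form gives
\begin{equation}\label{eq:wall}
g^0=|dA|^2+g^I+\sum_\beta\big|\sinh(\ad(Z+A))\,\vartheta_\beta\big|^2 .
\end{equation}
Here $g^I$ is a semidefinite form on $N_I$, positive on the fibres over $X_I$.
The singular values of the operator applied to $\vartheta_\beta$ are the
numbers $\sinh\alpha(H)\asymp e^{\beta(A)}$ with $\alpha|_{\fa_I}=\beta$. In the
A$\KK$H case we simply take $N_\emptyset=X$ and $N_{\{1\}}=M$.

Give $U_I^s$ a product metric from $N_I\times\fa_I$. For $I\subset J$ the
change of coordinates commutes with translations by $\fa_J$, and the overlap is
relatively compact modulo these translations. Hence the product metrics patch
to a complete metric $g_b$ of bounded geometry, for which $H$ is Lipschitz. We
denote its H\"older spaces by $C_b^{m,\kappa}$. All cutoff functions below are
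fixed and have bounded derivatives of all orders for $g_b$.

\subsection*{Extension across the walls}
For $I\subset J$ define $\pi_{JI}:X_I\to X_J$ by $\pi_J=\pi_{JI}\pi_I$. It is
within $O(\e)$ of the standard projection in $C^{3,\kappa}$.

\begin{lemm}\label{le:p}
For a fixed $s>0$ there are smooth maps $p_I:U_I^s\to X_I$, within $O(\e)$ of
$p_I^0$ in $C_b^{3,\kappa}$, such that $p_\emptyset=p^0_\emptyset$ and
$p_J=\pi_{JI}p_I$ on $U_I^s\cap U_J^s$ whenever $I\subset J$.
\end{lemm}

\begin{proof}
Start with $s=1$ and $p_\emptyset=p_\emptyset^0$. Suppose that the $p_I$ with
$|I|<m$ have been constructed, and let $|J|=m$. The maps $\pi_{JI}p_I$,
$I\subsetneq J$, agree on overlaps, because the index sets of overlapping
regions are nested. They define a map $q$ on $\bigcup_{I\subsetneq J}U_I^s$
which is $O(\e)$-close to $p_J^0$ where both are defined. Let $\chi$ be
supported in this union and equal to $1$ on $\bigcup_{I\subsetneq J}U_I^{s/2}$.
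Using the exponential map of a fixed metric on $X_J$, set
$p_J=\exp_{p_J^0}(\chi\exp_{p_J^0}^{-1}q)$. Do this for all $J$ with $|J|=m$,
and replace $s$ by $s/2$.
\end{proof}

From now on $U_I=U_I^s$. Identify $E^0_\alpha$ with $E_\alpha$ by projection,
and use this to turn fixed local coframes $\theta_0^a$ into coframes
$\theta^a$. Pull back those $\theta^a$ whose root does not vanish on $\fa_I$ by
a local section of $\pi_I$ close to a fixed section of $\pi_I^0$. This gives a
local coframe $\theta_I^a$ on $X_I$. Let $\beta_a$ now denote the restricted
root. The $\theta^a_I$ with $\beta_a\ge\beta$ span $C_I^\beta$. They also
satisfy \eqref{eq:dtheta}: after pulling back that equation, any term with a
factor of weight zero has its other factor in $C_I^{\beta_a}$.

Cover $M$ by finitely many charts $V=U_I\cap(B\times\fa_I)$, where $B$ is a
small ball in $N_I$. On $V$ let $(\eta^a)$ consist of the forms
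$p_I^*\theta^a_I$, together with the differentials of the coordinates on
$\fa_I$ and on the fibres of $N_I\to X_I$. Give the latter the weight
$\beta_a=0$. Put
\[
\omega^a=e^{\beta_a(A)}\eta^a ,
\]
and let $(e_a)$ be the dual frame. For $I=\emptyset$ this is \eqref{eq:cof}.
The same construction for the standard splitting gives $\eta_0$ and $\omega_0$.

\begin{lemm}\label{le:frames}
The following objects differ from their standard counterparts by $O(\e)$:
\begin{enumerate}
\item the vector fields $e_a$, in $C_b^{2,\kappa}$;
\item the coefficients of $d\omega^a$ in the coframe $\omega$, in
$C_b^{1,\kappa}$;
\item the transition matrices between the coframes of two charts, in
$C_b^{2,\kappa}$.
\end{enumerate}
The standard ones are bounded with all derivatives for $g_b$.
\end{lemm}

\begin{proof}
We have $\eta-\eta_0=O(\e)$ in $C_b^{2,\kappa}$. This gives (1), since
$e^{-\beta_a(A)}$ is bounded with all derivatives. For (2), the forms of weight
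zero are closed, and the others satisfy
\begin{equation}\label{eq:domega}
d\omega^a=\beta_a(dA)\wedge\omega^a+\sum_{\beta_b+\beta_c\ge\beta_a}
e^{(\beta_a-\beta_b-\beta_c)(A)}\,(c^a_{bc}\circ p_I)\,\omega^b\wedge\omega^c,
\end{equation}
in which no growing exponential occurs.

For (3), consider charts in $U_I$ and $U_J$, with $I\subset J$ and unweighted
coframes $\eta$ and $\tilde\eta$. On the overlap $A_I-A_J$ is bounded with all
derivatives. Up to fixed bounded factors we may therefore restrict all weights
to $\fa_J$ and evaluate them on $A_J$. Since $p_J=\pi_{JI}p_I$, the members of
either coframe with weight at least $\beta\ne0$ span the same bundle
$p_J^*C_J^\beta$. Hence $\tilde\eta^a=\sum_{\beta_b\ge\beta_a}f^a_b\eta^b$, with
$f^a_b$ within $O(\e)$ of its standard value. The entries of the weighted
transition matrix are $f^a_b\,e^{(\beta_a-\beta_b)(A_J)}$, and again no growing
exponential occurs. The same applies to its inverse.
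\end{proof}

Write $g^0=\sum\Gamma^V_{ab}\,\omega_0^a\omega_0^b$ on $V$. By \eqref{eq:wall},
or by our convention on A$\KK$H spaces, the matrix $\Gamma^V$ is uniformly
positive and bounded with all derivatives for $g_b$. With a partition of unity
$(\chi_V)$, define
\[
\hg=\sum_V\chi_V\sum_{a,b}\Gamma^V_{ab}\,\omega^a\omega^b .
\]
By Lemma \ref{le:frames}(3), the coefficients of $\hg$ on $V$ are
$\Gamma^V+O(\e)$ in $C_b^{2,\kappa}$. By (1), (2) and the Koszul formula, the
coefficients of its connection and curvature differ from those of $g^0$ by
$O(\e)$, in $C_b^{1,\kappa}$ and $C_b^{0,\kappa}$ respectively. Here each metric
is written in its own coframe. Since $\hg\ge c\,g_b$, the metric $\hg$ is
complete, $H$ is Lipschitz for it, and its curvature is bounded in
$\Lambda^{0,\kappa}$, all uniformly in $\e$. Moreover
\begin{equation}\label{eq:small}
\|\cE(\hg)\|_{\Lambda^{0,\kappa}}\le C\e .
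\end{equation}

\subsection*{Local geometry}
We say that $(M,g_n,z_n)$ \emph{converges} to $(M_\infty,z,b)$, where
$b:M_\infty\to\fa$, if the following holds. There are local diffeomorphisms
$\phi_n$ from sets exhausting $M_\infty$ to $M$, with $\phi_n(z)=z_n$, and
bundle isometries $TM_\infty\to\phi_n^*TM$. Under these the metrics,
connections and curvature tensors converge locally uniformly to those of
$M_\infty$, and $H-H(z_n)$ converges locally uniformly to $b$.

\begin{lemm}\label{le:lim}
Let $\hg_n$ be constructed as above with $\e_n\to0$, and suppose that
$\|g_n-\hg_n\|_{\Lambda^{2,\kappa}}\to0$. For any points $z_n$, a subsequence
of $(M,g_n,z_n)$ converges.
\begin{enumerate}
\item If $M$ is symmetric, then $M_\infty=(M,g^0)$, and $b$ is a limit of
functions $H\circ u_n-H(z_n)$ with $u_n\in G$ and $u_nz=z_n$. The $\phi_n$ are
given by the exponential maps at $z_n$.
\item If $M$ is A$\KK$H, then either $M_\infty=(M,g^0)$ and $b=H-H(z)$, or
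$M_\infty=\KK H^m$ and $b$ is a Busemann function.
\end{enumerate}
\end{lemm}

\begin{proof}
Write the equations for geodesics and parallel transport in terms of the
position and of the components in the frames $(e_a)$. For bounded velocities,
the system for $g^0$ is uniformly Lipschitz with respect to $g_b$. The system
for $g_n$ differs from it by $o(1)$, and so do the transition matrices.
Identify the two metrics on $T_{z_n}M$ by a linear isometry whose matrix in the
two frames tends to the identity. By Gronwall's inequality, corresponding
geodesics of bounded length stay at $g_b$-distance $o(1)$, and the components
of their parallel frames differ by $o(1)$. Hence the values of $H$ along them
differ by $o(1)$, as do the curvature tensors in the parallel frames.

In case (1) the curvature of $g_n$ in radially parallel frames therefore tends
to the constant curvature tensor of $g^0$. In exponential coordinates the
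metric and the connection form are recovered from it by solving the Jacobi
equation and integrating. So they converge too. As the limit has no conjugate
points, the exponential maps are local diffeomorphisms on larger and larger
balls. The Lipschitz functions $H\circ u_n-H(z_n)$ converge along a
subsequence.

In case (2) the claim is clear if $z_n$ is bounded. If $z_n$ tends to $y\in X$,
then by \eqref{eq:domega} the equations for $H$ and the frame components, and
the curvature coefficients, tend to those of the standard
$N_y\times\fa=\KK H^m$. There $H$ is a Busemann function, and we conclude as
before.
\end{proof}

\subsection*{The conformal metrics}
We return to the product, in the situation of Lemma \ref{le:prod}. Let $\hg$ be
the product of the metrics just constructed. For small $\rho$, its coefficient
matrix $\Gamma$ in the coframe \eqref{eq:cof} is exactly that of $g^0$. Under
the identifications $E_\alpha\cong E_\alpha^0$, put
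$D=\sum(\gamma_\alpha-\gamma_\alpha^0)$, so that
$\|D\|_{C^{0,\kappa}}\le C\e$. Let $D_\sigma$ be a mollification of $D$ on $X$
at scale $\sigma$. Then $D_\sigma-D$ is $O(\e\sigma^\kappa)$, and so is every
derivative of $D_\sigma$ of positive order in $\sigma\partial_\sigma$ and
$\sigma\partial_y$.

Define $\hg_\fc$ by replacing $\Gamma$ with $\Gamma+\chi(\rho)D_\rho$, where
$\chi$ has small support and equals $1$ near $0$. This is a smooth metric. Put
$\nu_1=\min(\kappa,\nu_0)$.

\begin{prop}\label{pr:approx}
The metric $\hg_\fc$ has conformal infinity $\fc$, and
\[
\|\hg_\fc-\hg\|_{\Lambda^{2,\kappa}}\le C\e,\qquad
\|\cE(\hg_\fc)\|_{\rho^{\nu_1}\Lambda^{0,\kappa}}\le C\e .
\]
\end{prop}

\begin{proof}
Each $e_a$ is either a constant vector field on $\fa$, or a vector field on $X$
multiplied by $e^{-\beta_a(H)}\le\rho$. The derivatives of $\log\rho$ on $\fa$
are bounded. So the derivatives of $D_\rho$ of orders one to three along the
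$e_a$ are $O(\e\rho^\kappa)$. This gives the first two assertions. With
\eqref{eq:small} it also gives the third wherever $\rho$ is bounded below.

Consider now a unit ball with centre $(y,H)$ and $\rho$ small. The components
of $\cE$ in a frame are a universal smooth function $F(J)$. Here $J$ consists
of the metric coefficients with two frame derivatives and the structure
functions with one. Let $J$ and $J^0$ be these data for $\hg_\fc$ and $g^0$.
Let $J_y$ and $J_y^0$ be the constant data of the homogeneous metrics attached
to $\fc$ and $\fc^0$ at $y$.

The ball projects to a set of diameter $O(\rho)$ in $X$. In \eqref{eq:domega}
the terms with $\beta_b+\beta_c>\beta_a$ carry a factor $O(\rho)$, and the
others, evaluated at $y$, are the structure constants of $N_y\times\fa$. Hence,
in $\Lambda^{0,\kappa}$ on the ball,
\begin{gather*}
J_y-J_y^0=O(\e),\qquad J^0-J^0_y=O(\rho^{\nu_1}),\\
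(J-J_y)-(J^0-J_y^0)=O(\e\rho^{\nu_1}).
\end{gather*}
It follows that $F(J)-F(J_y)-F(J^0)+F(J^0_y)=O(\e\rho^{\nu_1})$. The last three
terms on the left vanish, because the corresponding metrics are Einstein.
\end{proof}

\section{The linearized operator}\label{sec:lin}

Let $P$ denote either $L$ or the scalar Laplacian $\Delta=\nabla^*\nabla$, and
let $\cK_t$ be its heat kernel. For a weight $w$ with Lipschitz logarithm, put
\[
m_t(w;z)=\sup_{|f|\le w}\frac{|e^{-tP}f(z)|}{w(z)}
\le\int|\cK_t(z,z')|\,\frac{w(z')}{w(z)}\,dz' .
\]
Then $\|e^{-tP}\|_w=\sup_zm_t(w;z)$ is the operator norm on $wL^\infty$. By
Kato's inequality and Laplacian comparison, it is bounded for bounded $t$ in
terms of the curvature and the Lipschitz constant of $\log w$. Our main
external input is the following.

\begin{theo}[{Bamler \cite[Theorem 4.3 and Proposition 5.1]{Bam}}]\label{th:bam}
On an irreducible symmetric space of noncompact type and dimension at least
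three, the heat kernel of $L$ satisfies
$\|\cK_t(o,\cdot)\|_{L^1}\le C(2+t)^Ce^{-\lambda_0t}$ with $\lambda_0\ge0$.
Unless the space is real or complex hyperbolic, $\lambda_0>0$.
\end{theo}

We transfer such bounds to $\hg$ by semicontinuity.

\begin{lemm}\label{le:usc}
For a convergent sequence as in Lemma \ref{le:lim}, and fixed $s\ge0$ and
$T>0$,
\[
\limsup_n m^{g_n}_T(x_i^s;z_n)\le m_T^{M_\infty}(e^{-s\alpha_i(b)};z).
\]
\end{lemm}

\begin{proof}
Let $w_n=x_i^s/x_i^s(z_n)$, and choose $f_n$ with $|f_n|\le w_n$ which nearly
attain the suprema. The solutions $u_n=e^{-tP}f_n$ satisfy
$|u_n|+t^{1/2}|\nabla u_n|\le Cw_n$ for $t\le T$. Pull them back by $\phi_n$.
Along a subsequence $f_n$ converges weakly to some $f$ with
$|f|\le e^{-s\alpha_i(b)}$. By interior estimates we may also assume that $u_n$
converges locally uniformly for $t>0$, and $\nabla u_n$ weakly. The weak form
of the initial value problem involves only the metric, the connection and the
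curvature, so it passes to the limit. The limit grows at most exponentially,
and hence equals $e^{-tP}f$. Evaluate at $(z,T)$.
\end{proof}

\begin{prop}\label{pr:heat}
Let $M$ be a single factor as in the Main Theorem, and let $\nu>0$ be small.
There is $c>0$ such that for every $c'>0$ and all sufficiently small $\e$, the
operators $P=L^{\hg}$ and $P=\Delta^{\hg}$ satisfy
\[
\|e^{-tP}\|_{x_i^\nu}\le Ce^{-ct}\quad(1\le i\le r),\qquad
\|e^{-tP}\|_{1}\le Ce^{c't},
\]
with $C$ independent of the splitting. If $M$ has rank at least two, then also
$\|e^{-tL}\|_1\le Ce^{-ct}$.
\end{prop}

\begin{proof}
By the semigroup property, it suffices in each case to find one time $T$ at
which the norm is uniformly less than $1$. For the second estimate we apply
this to $P+c'$. By Lemmas \ref{le:lim} and \ref{le:usc}, it is enough to find
$T$ such that $m_T$ is uniformly less than $1$ on all the possible limits.

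\smallskip
\emph{Higher rank, $P=L$.} By Theorem \ref{th:bam} choose $T$ with
$\|\cK_T(o,\cdot)\|_{L^1}\le\frac14$. The kernel has Gaussian decay and $b$ is
$1$-Lipschitz. So $m_T\le\frac12$ on every limit, for all small $\nu\ge0$.

\smallskip
\emph{Higher rank, $P=\Delta$.} The unweighted bound is the maximum principle.
For $z=e^Ho$ we have $e^{-T\Delta}f(z)=\mathbb E f(e^Hke^Yo)$, where $k$ is
uniform in $K$ and $Y\in\overline{\fa^+}$ is independent of $k$. The law of $Y$
depends only on $T$. As $T\to\infty$, $Y/T$ converges in probability to a
vector of $\fa^+$, namely the sum of the positive roots with multiplicity
\cite{AS}. Hence $\mathbb E\,\alpha_i(Y)\to\infty$.

Put $Z=H(e^Hke^Yo)-H$, so that $|Z|\le|Y|$. Take an irreducible representation
of $G$ in which $K$ is orthogonal and $\fa$ symmetric, with highest restricted
weight $\lambda$ and unit highest weight vector $v$. The operator norm of
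$e^Hke^Y$ is $e^{\lambda(H+Z)}$. Therefore
\[
|\langle kv,v\rangle|\,e^{\lambda(H+Y)}\le e^{\lambda(H+Z)}\le e^{\lambda(H+Y)} .
\]
The function $\langle kv,v\rangle$ is real analytic and not identically zero on
the connected group $K$, so $\log|\langle kv,v\rangle|$ is integrable. Since
the highest weights span $\fa^*$, we obtain $\mathbb E|Z-Y|\le C$, independently
of $H$ and $T$. Fix $T$ such that $\mathbb E\,\alpha_i(Z)\ge1$ for all $H$ and
$i$. Then for small $\nu$,
\[
m_T(x_i^\nu;z)=\mathbb E\,e^{-\nu\alpha_i(Z)}\le1-\nu+C_T\nu^2\le1-\nu/2 .
\]
This holds at every $z$ by $K$-invariance, and passes to the limits by Fatou's
lemma.

\smallskip
\emph{Rank one, the limit $\KK H^m$.} Write $x=x_1$, and let the volume density
grow like $x^{-Q}$; thus $Q\ge2$. Since $|\cK_t(z,\cdot)|$ is radial,
\[
m_t(e^{-s\alpha_1(b)};z)\le\int|\cK_t(z,\cdot)|\,\varphi_s ,
\]
where the spherical function $\varphi_s$ is the mean of $e^{-s\alpha_1(b)}$
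over spheres about $z$. We have $\varphi_0=\varphi_Q=1$, and $\varphi_{Q/2}$
decays exponentially. By H\"older's inequality so does $\varphi_s$ for
$0<s<Q$.

The $L^2$ spectrum of $P$ is strictly positive; for $L$ this is Koiso's
formula, and uses $\dim M\ge3$. So $\|\cK_t(z,\cdot)\|_{L^2}$ decays
exponentially. For small $\eta>0$, the integral over the ball of radius
$\eta t$ then decays exponentially by Cauchy--Schwarz. The integral over the
complement does so by Theorem \ref{th:bam} and the decay of $\varphi_s$. Thus
$m_t$ decays exponentially for $0<s<Q$. For $s=0$ the same is true of $P+c'$,
again by Theorem \ref{th:bam}.

\smallskip
\emph{Rank one, the limit $(M,g^0)$.} Let $(P',w)$ be $(P,x^\nu)$ or
$(P+c',1)$, and fix $s\in(Q/2,Q)$. By the last step and Lemmas \ref{le:lim} and
\ref{le:usc}, there are $T$ and a compact set $B$ with the following property.
If $\cT=e^{-TP'}$, then $(1-1_B)\cT$ has norm at most $\frac12$ on both
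$wL^\infty$ and $x^sL^\infty$. The operator $1_B\cT$ is compact on $wL^\infty$,
by interior estimates. So any point $\lambda$ of the spectrum of $\cT$ on this
space with $|\lambda|\ge1$ is an eigenvalue. An eigenvector satisfies
\[
u=\big(\lambda-(1-1_B)\cT\big)^{-1}1_B\cT u\in x^sL^\infty\subset L^2,
\]
since the Neumann series converges in both spaces. Then $P'$ has a nonpositive
$L^2$ eigenvalue. This is impossible for $\Delta$, and is excluded for $L$ by
stability. Hence $\cT$ has spectral radius less than $1$, and
$\|e^{-tP'}\|_w\to0$.

In rank one, any sufficiently large time therefore works for both kinds of
limit.
\end{proof}

\begin{theo}\label{th:iso}
Let $M$ be as in the Main Theorem. For small $\nu>0$, and then for all small
$\e$,
\[
L^{\hg}:\rho^\nu\Lambda^{2,\kappa}\longrightarrow\rho^\nu\Lambda^{0,\kappa}
\]
is an isomorphism with uniformly bounded inverse. If $M$ is irreducible of rank
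at least two, this also holds for $\nu=0$.
\end{theo}

\begin{proof}
Since $\hg$ is a product, $L$ preserves the summands $\Sym^2T^*M_j$ and
$T^*M_j\otimes T^*M_l$ of $\Sym^2T^*M$. On the former
\[
e^{-tL}=e^{-tL_j}\prod_{l\neq j}e^{-t\Delta_l},
\]
each operator acting in its own variable. On the latter $L=\nabla^*\nabla$, so
$|e^{-tL}f|\le\prod_le^{-t\Delta_l}|f|$.

The weight $x_i^\nu$ depends on one factor only. Apply the first estimate of
Proposition \ref{pr:heat} in that factor, and the second, with $c'$ small, in
all the others. This gives $\|e^{-tL}\|_{x_i^\nu}\le Ce^{-ct/2}$ for every $i$.
Now $\rho^\nu\asymp\sum x_i^\nu$, so any $f\in\rho^\nu L^\infty$ is the sum of
the tensors $fx_i^\nu/\sum_lx_l^\nu\in x_i^\nu L^\infty$. Hence
\[
\|e^{-tL}\|_{\rho^\nu}\le Ce^{-ct/2}.
\]
Thus $u=\int_0^\infty e^{-tL}f\,dt$ solves $Lu=f$, and the Schauder estimates
bound it in $\rho^\nu\Lambda^{2,\kappa}$. If $Lu=0$, then $u=e^{-tL}u\to0$. The
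case $\nu=0$ follows in the same way from the last assertion of Proposition
\ref{pr:heat}.
\end{proof}

\section{The nonlinear equation}\label{sec:solve}

We use the DeTurck gauge, as in \cite{GL}. Put
$W=\tr_{g'}(\nabla^{g'}-\nabla^g)$, and say that $g'$ is \emph{in gauge}
relative to $g$ if $W=0$. Equivalently, the identity $(M,g')\to(M,g)$ is
harmonic. For $g'=g+k$ we have
\begin{equation}\label{eq:N}
\cE(g')-\tfrac12\mathcal L_Wg'=\cE(g)+\tfrac12L^gk
+\tfrac12\big(\cE(g)\circ k+k\circ\cE(g)\big)+\mathcal Q(k).
\end{equation}
Here $\mathcal Q$ is a smooth function of $k,\nabla k,\nabla^2k$ and the
curvature of $g$, vanishing to second order at $k=0$. Since $\rho$ is bounded,
for small $k,k'\in\rho^\nu\Lambda^{2,\kappa}$ we have
\begin{equation}\label{eq:Q}
\|\mathcal Q(k)-\mathcal Q(k')\|_{\rho^\nu\Lambda^{0,\kappa}}
\le C(\|k\|+\|k'\|)\,\|k-k'\| .
\end{equation}
We also need the usual slice statement.

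\begin{lemm}\label{le:gauge}
Let $g$ be complete, with $\Ric^g\le-\frac12g$, with bounded curvature
derivatives of all orders, and with $\log\rho$ Lipschitz. Let $\nu\ge0$ be
small. If $g'-g$ is small in $\rho^\nu\Lambda^{2,\kappa}$, there is a
diffeomorphism $\psi$ such that $\psi_*g'$ is in gauge relative to $g$ and
$\|\psi_*g'-g\|\le C\|g'-g\|$ in that norm.
\end{lemm}

\begin{proof}
Consider the tension field of $\psi=\exp\xi:(M,g')\to(M,g)$, transported back
along the geodesics. It is a smooth function of $g'$ and of
$\xi\in\rho^\nu\Lambda^{3,\kappa}$, with values in
$\rho^\nu\Lambda^{1,\kappa}$. Its derivative in $\xi$ at $(g,0)$ is
$-(\nabla^*\nabla-\Ric)$. By Kato's inequality, the time one heat operator of
$\nabla^*\nabla-\Ric$ has norm at most $e^{-1/2}(1+C\nu)<1$ on
$\rho^\nu L^\infty$. So this derivative is invertible. The implicit function
theorem gives a harmonic $\psi$ with $\|\xi\|\le C\|g'-g\|$. It is a proper
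local diffeomorphism homotopic to the identity, hence a diffeomorphism.
Finally, $\psi_*g'-g=\psi_*(g'-\psi^*g)$ gives the estimate.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $\nu\le\nu_1$ small, and use $\hg_\fc$ as the background in \eqref{eq:N}.
By Proposition \ref{pr:approx}, the constant term is $O(\e)$ in
$\rho^\nu\Lambda^{0,\kappa}$, and the linear part differs from
$\frac12L^{\hg}$ by $O(\e)$ in operator norm. By Theorem \ref{th:iso},
\eqref{eq:Q} and the contraction principle, \eqref{eq:N} vanishes for some $k$
with $\|k\|_{\rho^\nu\Lambda^{2,\kappa}}\le C\e$. The metric $g=\hg_\fc+k$ is
complete and has conformal infinity $\fc$. It is smooth by elliptic regularity.

The contracted Bianchi identity for $g$ gives $\nabla^*\nabla W=\Ric(W)$. Since
$\Ric^g\le-\frac12g$, we obtain $\Delta|W|^2\le-|W|^2$. As $W$ is bounded, the
Omori--Yau maximum principle gives $W=0$. So $g$ is Einstein.

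Being Einstein with bounded curvature, $g$ has uniformly bounded curvature
derivatives of all orders. If $g'$ is an Einstein metric within $\delta$ of
$g$, Lemma \ref{le:gauge} gives an isometric metric $g+k'$ with
$\frac12L^gk'+\mathcal Q(k')=0$ and $\|k'\|\le C\delta$. Since
$L^g-L^{\hg}=O(\e)$, it follows that $\|k'\|\le C\|k'\|^2$. Hence $k'=0$ if
$\delta$ is small.
\end{proof}

When $M$ is symmetric, the proof of Lemma \ref{le:lim} shows that the curvature
of $g$ in parallel frames along unit geodesics is uniformly close to that of
$g^0$. Interpolating with the bound on $\nabla^2R$, we see that
$\sup|\nabla R|\to0$ as $\e\to0$.

\section{Projective planes at infinity}\label{sec:planes}

Let $M$ be one of the spaces \eqref{eq:four}. Its positive roots are
$\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$. The spaces $X_{\{1\}}$ and
$X_{\{2\}}$ are the projective plane $\PP=\KK P^2$ and its space of lines
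$\PP^*$, and $X\subset\PP\times\PP^*$ is the incidence relation. We perturb
this relation, as in the theory of smooth projective planes \cite{McK}.

Let $Y$ be the image of \emph{any} smooth embedding
$(\pi_{\{1\}},\pi_{\{2\}}):X\to\PP\times\PP^*$ which is $\e$-close to the
inclusion in $C^{3,\kappa}$. Put
\[
E_{\alpha_i}=\ker d\pi_{\{i\}},\qquad
E_{\alpha_1+\alpha_2}=E^0_{\alpha_1+\alpha_2}.
\]
Condition \eqref{eq:br} says only that $E_{\alpha_1}$ and $E_{\alpha_2}$ are
integrable. So the splitting is admissible and globally integrable. By
\eqref{eq:small} and the case $\nu=0$ of Theorem \ref{th:iso}, the argument of
\S\ref{sec:solve} gives a complete Einstein metric $g_Y$ with
\[
\|g_Y-\hg\|_{\Lambda^{2,\kappa}}\le C\e .
\]
When $\KK=\RR$, the groups $N_y$ are Heisenberg groups, and rescaling the
metric on $E_{\alpha_1+\alpha_2}$ gives a $G$-conformal structure. By the
uniqueness argument with $\nu=0$, $g_Y$ is then isometric to the metric of the
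Main Theorem.

\begin{theo}\label{th:planes}
Fix small balls $O\subset\PP$ and $O^*\subset\PP^*$ such that $O\times O^*$
meets $X$. Consider the submanifolds $Y$ which are sufficiently close to $X$
and agree with it outside $O\times O^*$. Then $g_Y$ is symmetric only if $Y=X$.
Those $Y$ for which $g_Y$ is in a given isometry class lie in countably many
orbits of the Lie group of continuous collineations of $\PP$.
\end{theo}

The $Y$ depend on arbitrary functions, while this group is finite dimensional.
So we obtain an infinite dimensional family of Einstein metrics modulo
isometry. The proof consists in recovering $Y$ from $g_Y$.

\begin{lemm}\label{le:bmap}
Let $Y_n,Y_n'\to X$, and let $F_n:(M,g_{Y_n})\to(M,g_{Y'_n})$ be isometries
whose $1$-jets at $o$ tend to that of the identity. For large $n$ there are
homeomorphisms of $\PP$ and $\PP^*$, tending uniformly to the identity, whose
product carries $Y_n$ to $Y_n'$.
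\end{lemm}

\begin{proof}
Both sequences of metrics tend to $g^0$ in $C^2$ on compact sets, so
$F_n\to\mathrm{id}$ locally uniformly. Fix a compact arc $\Omega$ of unit
vectors in $\fa^+$. The rays $s\mapsto(y,sA)$, $A\in\Omega$, have speed
$1+o(1)$. Put
\[
u_n=H\circ F_n-H,\qquad D_n(z)=\sup_{d(z,z')\le1}|u_n(z')-u_n(z)| .
\]
We claim that $D_n\to0$ uniformly on the union of these rays.

If not, then for some arbitrarily small $\eta>0$, along a subsequence, there is
a least $s_n$ for which $D_n=\eta$ at a point $z_n=(y_n,s_nA_n)$. We have
$s_n\to\infty$ and $|u_n(z_n)|\le2\eta s_n$. So all the $\alpha_i(H)$ tend to
infinity both at $z_n$ and at $F_n(z_n)$. Apply Lemma \ref{le:lim} at these two
sequences of points. Since $F_n$ commutes with the exponential maps, we obtain
two functions $b,b'$ on one copy of the symmetric space.

Both are Iwasawa projections, composed with isometries. Indeed, let $\bar n$
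belong to the nilpotent group of the negative roots. If all
$\alpha_i(H_n)\to\infty$, then $e^{H_n}\bar ne^{-H_n}\to1$, and so
$H(e^{H_n}\bar ne^Ao)-H_n\to A$. Thus, for a unit vector $A\in\fa^+$,
$\langle b,A\rangle$ is the Busemann function of a point $\xi(A)$, and $\xi$
parametrizes a Weyl chamber at infinity isometrically. Define $\xi'$ from $b'$
in the same way.

Let $A=\lim A_n$. The rays through $z_n$, followed backwards, converge to a
curve of speed at most $1$ along which $\langle b,A\rangle$ decreases at unit
rate. This is the geodesic ray to $\xi(A)$. Along it $b'-b$ changes by at most
$\eta$ per unit length, by the minimality of $s_n$. On the other hand, the
asymptotic slope of $\langle b',A\rangle$ along this ray is
$-\cos\angle(\xi(A),\xi'(A))$, where $\angle$ is the Tits angle \cite{BGS}. So
this angle is small. Since $A$ stays away from the walls, the two chambers
coincide. Then $b'=\sigma b$, where $\sigma$ is one of the two linear
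isometries of $\fa^+$. But $D_n(z_n)=\eta$ gives $\|\sigma-1\|=\eta$, which is
impossible for small $\eta$. This proves the claim.

Fix a large $n$ and drop it from the notation. For large $A$ in the cone over
$\Omega$, write $F(y,A)=(\phi(y,A),h(y,A))$. By the claim, $h$ and its
increments along the rays are close to those of $A$, with error $o(1)$ per unit
length. Since $F$ is an isometry,
\begin{equation}\label{eq:phi}
|\theta^a(\partial_A\phi)|\le Ce^{-\beta_a(h)}\le Ce^{-c|A|}.
\end{equation}
So $\phi(y,A)$ converges uniformly, as $A\to\infty$ in the cone, to a
continuous map $f:X\to X$. This map tends to the identity as $n\to\infty$.

By \eqref{eq:phi}, the path $s'\mapsto(\phi(y,s'A),h(y,sA))$, $s'\ge s$, has
speed $O(e^{-c(s'-s)})$. So $(f(y),h(y,sA))$ stays at bounded distance from
$F(y,sA)$. Its image under $F^{-1}$ stays at bounded distance from $(y,sA)$,
and hence has $X$ component tending to $y$. Thus $f'\circ f=\mathrm{id}$, where
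$f'$ is the map obtained from $F^{-1}$ and a larger arc. By invariance of
domain, $f$ is a homeomorphism.

Finally, we may assume that $\Omega$ contains a vector $A$ with
$\alpha_2(A)>2\alpha_1(A)$. If $c$ is a path in a fibre of $\pi_{\{1\}}$, then
$(c,sA)$ has length $O(e^{s\alpha_1(A)})$, and so has its image under $F$. Along
the image $\alpha_2(h)\ge\frac32s\alpha_1(A)$. Hence the length of
$\pi'_{\{1\}}\phi(c,sA)$ tends to zero as $s\to\infty$. So $f$ maps fibres of
$\pi_{\{1\}}$ into fibres of $\pi'_{\{1\}}$. The same holds for the other
fibration and for $f'$. The induced maps of $\PP$ and $\PP^*$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:planes}]
Suppose that $f_1\times f_2$ is uniformly close to the identity and carries $Y$
to $Y'$, both as in the statement. On the complement $U$ of a closed ball
slightly larger than $O$, the map $f_1$ preserves ordinary collinearity in both
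directions. By the local fundamental theorem of projective geometry \cite{Low},
such a homeomorphism between open subsets of $\KK P^2$ is the restriction of a
continuous collineation $u$. Every line has at least two points in $U$, so
$f_2=u$. Every point lies on two lines far from $O^*$, so $f_1=u$ everywhere.
By Lemma \ref{le:bmap}, we conclude that $Y'=uY$ whenever $g_Y$ and $g_{Y'}$
are related by an isometry whose $1$-jet at $o$ is sufficiently close to the
identity.

Suppose that uncountably many $Y$, in distinct orbits, admit isometries $F_Y$
onto one manifold. Their $1$-jets at $o$ lie in a second countable space, so
one of them is a limit of others. Then some $F_{Y}^{-1}F_{Y'}$ with $Y'\ne Y$
has its $1$-jet as close to the identity as we please. This is a contradiction.

Suppose that $g_Y$ is symmetric. Its curvature at $o$ is close to that of
$g^0$, and there are finitely many normalized symmetric Einstein spaces in each
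dimension. So $g_Y$ is isometric to $g^0$, by an isometry which we may take to
fix $o$. Its differential almost preserves the metric and the curvature tensor
of $g^0$, and is therefore close to the compact isotropy group. After composing
with an element of that group, we obtain $Y=uX=X$.
\end{proof}

\section{The role of the hypotheses}\label{sec:sharp}

\subsection*{Hyperbolic plane factors}
Let $M=\mathbb D\times N$, where $\mathbb D=\{|\zeta|<1\}$ is the hyperbolic
plane and $N=\RR H^{n+1}$, $n\ge2$. The constructions of \S\ref{sec:approx}
still apply. Let $\Xi\not\equiv0$ be a smooth trace-free symmetric tensor on
$S^n$. On $X=S^1_\vartheta\times S^n$, define $\fc_\e$ by keeping the splitting
and replacing $\gamma^0_{\alpha_2}$ with
$\gamma_{\alpha_2}^0+\e\cos\vartheta\;\Xi$.

\begin{theo}\label{th:H2}
For any $\nu,C>0$ and all small $\e>0$, there is no Einstein metric $g_\e$ with
$\|g_\e-\hg_{\fc_\e}\|_{\rho^\nu\Lambda^{2,\kappa}}\le C\e$.
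\end{theo}

This is consistent with the main theorem of \cite{BM11}, since $L$ has an $L^2$
kernel on $\mathbb D$. The obstruction appears at second order. It is the Hopf
differential of the harmonic extension $U=\operatorname{Re}\zeta$ of
$\cos\vartheta$.

\begin{proof}
Suppose that $g_\e$ exists for a sequence $\e\to0$. We may take $\nu$ small.
Since the data are smooth, we may omit the mollification in $\hg_{\fc_\e}$. By
Lemma \ref{le:gauge} we may assume that $g_\e$ is in gauge relative to
$\hg_{\fc_\e}$.

Choose $y\in S^n$ with $\Xi(y)\ne0$. Translate along a geodesic of $N$ towards
$y$, and pass to a limit in $C^2_{\mathrm{loc}}$ with $\e$ fixed. In upper
half-space coordinates $x_2^{-2}\Xi$ converges to a tensor
$\bar\Xi=x^{-2}\sum\Xi_{ab}\,dy^ady^b$, with a constant nonzero trace-free
matrix. It is invariant under the simply transitive solvable group $S$ of
translations and dilations. It is divergence-free, and $L^N\bar\Xi=0$ because
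it is tangent to a family of hyperbolic metrics. Put
$\tilde U=\chi(x_1)\cos\vartheta$ and, with a larger $C$,
\[
\cB=\{h:\ \|h-\tilde U\bar\Xi\|_{x_1^\nu\Lambda^{2,\kappa}}\le C\}.
\]
This set is compact in $C^2_{\mathrm{loc}}$. Those $h\in\cB$ for which
$g^0+\e h$ is Einstein and in gauge relative to $g^0+\e\tilde U\bar\Xi$ form a
closed $S$-invariant subset, which we have just seen to be nonempty. As $S$ is
amenable, this subset carries an invariant probability measure $\mu_\e$. Let
$\mu$ be a weak limit as $\e\to0$. Every $h$ in its support satisfies $Lh=0$
and $Bh=0$, where $B=\delta+\frac12d\tr$ is the Bianchi operator.

The tensors $\operatorname{Re}(a\zeta^md\zeta^2)$, $a\in\CC$, are trace-free,
divergence-free and annihilated by $L^{\mathbb D}$. They are integrable on
$\mathbb D$ together with their covariant derivatives. Let
$q=\operatorname{Re}d\zeta^2$ and
$\ell(h)=\int_{\mathbb D\times\{o\}}\langle h,q\rangle$. The linearization of
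$\cE$ at $g^0$ is $\cE'=\frac12L-\delta^*B$. If $h$ is $S$-invariant and
bounded in $C^2$, its restriction to $T\mathbb D$ is constant along $N$.
Integration by parts then gives
\begin{equation}\label{eq:ell}
\ell(\cE'h)=0 .
\end{equation}
Now integrate the expansion $0=\cE'h+\frac\e2\cE''(h,h)+O(\e^2)$ against
$\mu_\e$, apply $\ell$, and use \eqref{eq:ell} for $\int h\,d\mu_\e$. In the
limit we obtain
\begin{equation}\label{eq:obs}
\int\ell\big(\cE''(h,h)\big)\,d\mu(h)=0 .
\end{equation}

We next determine the support of $\mu$. The tensor $k=h-U\bar\Xi$ satisfies
$Lk=0$, $Bk=0$ and $k=O(x_1^\nu)$. On $\mathbb D$ the spherical function
$\varphi_\nu\asymp x_1^\nu$ has eigenvalue $\nu(1-\nu)>0$, so
$\|e^{-t\Delta}\|_{x_1^\nu}$ decays exponentially. The proof of Theorem
\ref{th:iso} then shows that the $\Sym^2T^*N$ component and the mixed component
of $k$ vanish. So does its trace, on which $L$ acts by $\Delta+2$. Since
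$Bk=0$, on each copy of $\mathbb D$ the tensor $k$ is the real part of a
holomorphic quadratic differential.

Its Taylor coefficients are determined by the functions
$f=\int_{\mathbb D}\langle k,\operatorname{Re}(a\zeta^md\zeta^2)\rangle$, which
are bounded and harmonic on $N$. By invariance, $\int f^2d\mu$ is constant on
$N$. Taking its Laplacian gives $\int|df|^2d\mu=0$. Hence, for almost every
$h$, the tensor $k$ is pulled back from $\mathbb D$.

For such $h$ consider the $S$-invariant metrics
\[
g(\tau)=(g_{\mathbb D}+\tau k)+g_N\big(e^{\tau U\bar\Xi}\,\cdot\,,\cdot\big),
\]
which satisfy $g'(0)=h$. The projection to $\mathbb D$ is a Riemannian
submersion with minimal fibres and integrable horizontal distribution. By
O'Neill's formula \cite[9.36]{Bes},
\[
\cE(g(\tau))|_{T\mathbb D}=(K_\tau+1)(g_{\mathbb D}+\tau k)
-\tfrac14\tau^2|\bar\Xi|^2\,dU^2,
\]
where $K_\tau$ is the curvature of $g_{\mathbb D}+\tau k$. Since $k$ is
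trace-free and divergence-free, $K_\tau+1=O(\tau^2)$. So the first term
contributes $O(\tau^3)$ to $\ell$. Applying \eqref{eq:ell} to $g''(0)$, we find
\[
\ell\big(\cE''(h,h)\big)=-\tfrac12|\bar\Xi|^2\int_{\mathbb D}\langle dU^2,q\rangle<0,
\]
because $q=dU^2-(d\operatorname{Im}\zeta)^2$. This contradicts \eqref{eq:obs}.
\end{proof}

\subsection*{Global integrability}
By the remark at the end of \S\ref{sec:solve}, the metrics of the Main Theorem
are nearly symmetric in the sense of the next statement. No such metric,
Einstein or not, exists unless the leaves close up.

\begin{prop}\label{pr:nec}
Let $M$ be symmetric, and take a sequence of admissible splittings tending to
the standard one in $C^{2,\kappa}$. Suppose that there are complete metrics
$g_n$ on $M$ with $\sup|\nabla R|\to0$. Suppose also that on
$\{\min\alpha_i(H)\ge3\}$ their coefficients in the coframes \eqref{eq:cof}
tend to those of $g^0$, uniformly and with two frame derivatives. Then for
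large $n$ every leaf of every $\cF_I$ is compact, and is a graph over a fibre
of $\pi_I^0$.
\end{prop}

\begin{proof}
Let $c$ be a loop at $y$ in a fibre of $\pi^0_I$, of length at most one plus
twice the diameter of the fibre. Using a tubular neighbourhood, lift it to a
path $c_n$ in the leaf through $y$. This path ends on the normal disc at $y$.
It suffices to show that for large $n$ all these lifts are closed, for then the
lifts of minimizing geodesics from $y$ define the required graph.

Let $\alpha_i(H_s)$ equal $4$ for $i\in I$ and $s\ge4$ for $i\notin I$. In the
respective frames, the velocities of $(c_n,H_s)$ and $(c,H_s)$ are bounded and
differ by $o(1)$, and the same is true of the connection coefficients. This is
uniform in $c$ and $s$. Hence the developments of these two paths, for $g_n$
and $g^0$, differ by $o(1)$. Since $\nabla R\to0$, the metrics $g_n$ converge to
$g^0$ in exponential coordinates, as in Lemma \ref{le:lim}. As $(c,H_s)$ is
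closed, the ends of $(c_n,H_s)$ are joined by a path of length $o(1)$.

The projection of this path to $X$ is short, and its length transverse to
$\cF_I$ is $O(e^{-s})$. Fix a large $n$ and let $s\to\infty$. We see that the
ends of $c_n$ lie in the same plaque of $\cF_I$. They also lie on the same
normal disc, so they coincide.
\end{proof}

\subsection*{Stability}
Stability is necessary for Theorem \ref{th:iso}. Suppose that
$L^{M_1}\phi=-\mu\phi$ on an A$\KK$H factor, with $0\ne\phi\in L^2$ and
$\mu\ge0$. Then $\phi=O(x_1^\nu)$ for small $\nu$; see \cite[\S3]{BM11}. A
symmetric factor $M_2$ has a bounded spherical function $u$ with
$\Delta u=\mu u$, and $u\phi$ lies in the kernel of $L$ on
$\rho^\nu\Lambda^{2,\kappa}(M_1\times M_2)$. We do not know whether the
existence statement survives for products of three or more nondegenerate
factors when one of them is unstable.

\end{document}
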